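\documentclass[11pt]{amsart}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\XX}{\mathbb{X}}
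\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vG}{\varGamma}
\newcommand{\exend}{\hfill $\Diamond$}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Chowla's conjecture and large normalisers]{Chowla's conjecture for
number-theoretic shifts\\[2mm] with large normaliser}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Liouville and M\"obius functions are evaluated on an indefinite integral
quadratic form in $d\ge4$ variables. The resulting configurations on $\ZZ^d$
generate shifts whose normaliser contains an arithmetic lattice. We use these
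extended symmetries to prove Chowla's conjecture for them, for correlations of
every order and with ordinary averages, on the cone of vectors with indefinite
orthogonal complement. Sarnak's disjointness conjecture follows on the same
cone. In particular, both conjectures hold without restriction in every order
of an indefinite quaternion algebra over $\QQ$, including the ring of integer
$2\times2$ matrices.
\end{abstract}

\maketitle

\section{Introduction}

The square-free integers, the visible points of a lattice and the $k$-free
integers of a number field all generate shift spaces with a rich structure.
Baake, Bustos, Huck, Lema\'nczyk and Nickel \cite{BBHLN} showed that, from
dimension two on, such shifts can have a large group of extended symmetries.
For the real quadratic fields they treat, the topological normaliser contains
the infinite unit group. The normaliser has since been determined for all
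number fields \cite{GK}, and large normalisers have been found for minimal
shifts \cite{CP}. In these works, the normaliser serves as an invariant. Here,
we use it as a tool to prove arithmetic statements.

The square-free shift entered dynamics as the accessible part of a harder
object \cite{Sarnak}. It is generated by $\mu^2$, where $\mu$ is the M\"obius
function, and the central question concerns the signs of $\mu$, or those of
the Liouville function $\lambda$. Chowla's conjecture \cite{Chowla} says that
these signs are asymptotically independent. It implies Sarnak's conjecture that
$\mu$ does not correlate with any system of zero entropy. Over $\ZZ$, it is
known with logarithmic averages for two points \cite{Tao} and for any odd
number of points \cite{TT}, and the two-point case with ordinary averages is
proved in the recent preprint \cite{OAI}. Higher even orders are open; see
\cite{Li}. All orders are known in $\mathbb{F}_q[T]$ for suitable $q$
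\cite{SS}. For polynomials in several variables, cancellation is known for
products of independent linear forms \cite{GT,GTZ}, for a binary quadratic
form times linear forms \cite{FH}, and when the number of variables is large
in terms of the degree; see \cite{WY}. To our knowledge, the conjecture has
not been proved to all orders for the norm form of any ring of characteristic
zero.

Let $Q$ be an integral quadratic form of signature $(p,q)$, with $p\ge2$,
$q\ge1$ and $d=p+q\ge4$. Our main result (Theorem~\ref{thm:main}) gives
\begin{equation}\label{eq:intro}
  \lim_{N\to\infty}\frac{1}{N^d}\sum_{x\in\ZZ^d\cap N\Omega}
  \lambda\bigl(Q(x+n_0)\bigr)\cdots\lambda\bigl(Q(x+n_k)\bigr)\,=\,0
\end{equation}
for every $k\ge0$, all distinct $n_0,\dots,n_k\in\ZZ^d$ and every bounded,
Jordan measurable set $\Omega\subset\{Q>0\}$. When $q\ge2$, the last inclusion
is not needed. The shifts $n_i$ are fixed, and their number is not limited by
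$d$. The first factor may be replaced by $\mu$, and the others by arbitrary
bounded functions of $Q(x+n_i)$. Thus $\lambda\circ Q$ is generic for the
Bernoulli measure, the signs of $\mu\circ Q$ are independent, and Sarnak's
conjecture holds for both (Corollary~\ref{coro:shifts}). The reduced norm of an
indefinite quaternion algebra has signature $(2,2)$. So the result covers the
non-commutative analogues of the real quadratic rings in \cite{BBHLN}.

For collinear $n_i$, we deduce \eqref{eq:intro} from the Gowers uniformity of
$\lambda$ in almost all short intervals, due to Matom\"aki, Radziwi\l\l, Tao,
Ter\"av\"ainen and Ziegler \cite{MRTTZ}. Most of our work goes into a purely
dynamical statement (Theorem~\ref{thm:upgrade}): for configurations that are
invariant under the integral orthogonal group of $Q$, independence along lines
implies independence. The closest earlier result of this type is due to
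Fr\k{a}czyk and Machado \cite{FM}, who study random subsets of $\ZZ^d$ with an
$\SL(d,\ZZ)$-invariant law by averaging over integral unipotent matrices. That
approach is not available here. The group does not preserve the averaging
regions $N\Omega$, and it contains no non-trivial unipotent element when $Q$ is
anisotropic over $\QQ$. Instead, we show that a non-zero correlation produces a
field of polynomial complexity that correlates with the given configuration.
\smallskip

Section~\ref{sec:prelim} collects notation and the results we quote, and
Section~\ref{sec:example} describes the example of integer matrices. The
dynamical theorem is stated in Section~\ref{sec:general} and translated into a
problem on random marked lattices. Section~\ref{sec:kernels} studies averages
over the stabiliser of a vector, Section~\ref{sec:extremal} constructs the
field by a variational argument, and Section~\ref{sec:complexity} bounds its
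complexity. We return to arithmetic in Section~\ref{sec:NT}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $Q$ is a non-degenerate integer-valued quadratic form on $\ZZ^d$ of
signature $(p,q)$ with
\begin{equation}\label{eq:signature}
   p\ge2,\qquad q\ge1,\qquad d=p+q\ge4 ,
\end{equation}
and $B$ is the symmetric bilinear form with $B(x,x)=Q(x)$. Let $G$ be the
identity component of $\SO(Q,\RR)$, and let $\vG=G\cap\GL(d,\ZZ)$. The group
$G$ is semisimple without compact factors and acts irreducibly on $\RR^d$. The
subgroup $\vG$ is a lattice, so $\cL=\{g\ZZ^d:g\in G\}\simeq G/\vG$ carries a
Haar probability measure. A \emph{region} is a bounded, Jordan measurable set
$\Omega\subset\RR^d$. Sums over $N\Omega$ run over its integer points.

The shift acts on configurations $F$ on $\ZZ^d$ by $(T_xF)(n)=F(x+n)$, and
$\vG$ acts by $(\gamma F)(n)=F(\gamma^{-1}n)$. If $F$ is $\vG$-invariant, then
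$\vG$ preserves the orbit closure $\XX_F$ and normalises the shift action on
it. This applies to $F=f\circ Q$ for any function $f$ on $\ZZ$. We regard
$\lambda$ and $\mu$ as even functions on $\ZZ$, with $\lambda(0)=1$ and
$\mu(0)=0$.

Call a bounded function $f\colon\ZZ\to\CC$ \emph{locally uniform} if, for all
$s\in\NN$ and $c>0$,
\[
   \lim_{X\to\infty}\frac1X\sum_{|m|\le X}\|f\|_{U^s([m,\,m+c\sqrt X])}=0 ,
\]
where $U^s$ is the normalised Gowers norm on an interval. This property passes
from $f$ to its real and imaginary parts and to $m\mapsto f(-m)$. For $a\in\NN$
and $c\in\ZZ$, it also passes to the function that equals $f((m+c)/a)$ when
$a\mid m+c$ and vanishes otherwise, since affine substitutions preserve
parallelepipeds. Our only deep arithmetic input is the following.

\begin{fact}[{\cite[Thm.~1.5 and Cor.~1.6]{MRTTZ}}]\label{fact:MRTTZ}
The functions $\lambda$ and $\mu$ are locally uniform. \qed
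\end{fact}

\begin{fact}\label{fact:vN}
Let $f$ be locally uniform and let $f_1,\dots,f_l$ be bounded. For distinct
non-zero integers $j_1,\dots,j_l$, any integers $c_1,\dots,c_l$ and any $C>0$,
\[
  \sum_{|m|\le CN^2}\ \sum_{|b|\le CN} f(m)\prod_{i=1}^l f_i(m+j_ib+c_i)
  \,=\,o(N^3).
\]
\end{fact}

\begin{proof}
Cut the range of $m$ into intervals of length $N$, starting at a point for which
the mean Gowers norm of $f$ on these intervals is $o(1)$. On each interval,
apply the generalised von Neumann inequality \cite[Prop.~7.1]{GT} to the
pairwise independent forms $m$ and $m+j_ib$.
\end{proof}

Next, let $W\subset\RR^d$ be a three-dimensional subspace on which $Q$ is
non-degenerate and indefinite. We write $y=\pi y+y^\perp$ with $\pi y\in W$ and
$y^\perp\in W^\perp$, and call $y^\perp$ the \emph{height} of $y$. Choose
coordinates in which $\pm Q=z_1^2+z_2^2-z_3^2$ on $W$, and let $|\cdot|$ be the
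Euclidean norm in these coordinates. Fix any Euclidean norm on $W^\perp$. Put
$z_\pm=(z_3\pm z_1)/\sqrt2$ and $z_0=z_2$, with corresponding orthonormal basis
$e_+,e_0,e_-$. For $z\in\RR^d$, these coordinates refer to $\pi z$.

Let $H\simeq\PSL(2,\RR)$ be the identity component of $\SO(Q|_W)$, acting
trivially on $W^\perp$. It contains the circle $K$ of rotations in $(z_1,z_2)$,
the elements
\[
   a_s\colon(z_+,z_0,z_-)\longmapsto(sz_+,z_0,s^{-1}z_-)\qquad(s>0),
\]
and the unipotent one-parameter group $U$ that fixes $e_+$. By Moore's theorem
\cite[Ch.~2]{Zimmer}, $U$ acts ergodically on $\cL$. Indeed, $G$ is simple
unless $(p,q)=(2,2)$. In that case, $U$ lies in neither simple factor, because
the nilpotent elements of a factor square to zero on $\RR^4$, while the
generator of $U$ does not.

For an arc $I\subseteq K$, let $\beta^I_r$ be the normalised Haar measure on
$I\{a_s:r\le s\le2r\}K$, and put $\beta_r=\beta_r^K$. If $h=\kappa'a_s\kappa$ has
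law $\beta^I_r$, then $\kappa'$, $s$ and $\kappa$ are independent, with
$\kappa'$ uniform in $I$ and $\kappa$ uniform in $K$.

\begin{fact}[{\cite[Thm.~1.1]{BN}}]\label{fact:BN}
Let $H$ act on a standard probability space by measure-preserving maps, and let
$w$ be bounded and measurable. As $r\to\infty$, the averages
$\int w(h\,\cdot)\dd\beta^I_r(h)$ converge almost everywhere to the conditional
expectation of $w$ on the $H$-invariant sets. The same holds when the range
$[r,2r]$ is replaced by $[r,(1+\eps)r]$. \qed
\end{fact}

Finally, we need a special case of the Tur\'an--Nazarov inequality \cite{Naz}.

\begin{fact}\label{fact:trig}
Let $t\ne0$ be a trigonometric polynomial of degree at most $1$ on $K$. For
every arc $I$, the proportion of $I$ on which $|t|\le\eps\sup_I|t|$ is at most
$C\sqrt\eps$, where $C$ is absolute. \qed
\end{fact}

This applies to each coordinate of $\kappa z$, for $z\in W$. Note also that
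$\max_{\kappa}|(\kappa z)_\pm|\ge|z|/\sqrt2$.

\section{Integer matrices and their shift spaces}\label{sec:example}

Take $\ZZ^4=\Mat(2,\ZZ)$ and $Q=\det$. For a non-singular matrix $x$, the sign
$\lambda(\det x)$ records the parity of the number of irreducible factors of
$x$. It is invariant under $x\mapsto uxv$ for $u,v\in\GL(2,\ZZ)$, so the unit
group acts by extended symmetries from both sides. The same is true in any
order $\cO$ of an indefinite quaternion algebra over $\QQ$, with the reduced
norm $\mathrm{N}$ in place of the determinant. The following is a special case
of Theorem~\ref{thm:main}.

\begin{coro}\label{coro:quaternion}
Let $\cO$ be an order in an indefinite quaternion algebra over $\QQ$, and let
$n_0,\dots,n_k\in\cO$ be distinct. For every region $\Omega\subset\cO\otimes\RR$,
\[
   \sum_{x\in\cO\cap N\Omega}\ \prod_{i=0}^k\lambda\bigl(\mathrm{N}(x+n_i)\bigr)
   \,=\,o(N^4).
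\]
The same holds for $\prod_i\mu(\mathrm{N}(x+n_i))^{\epsilon_i}$ with
$\epsilon_i\in\{1,2\}$ not all equal to $2$. \qed
\end{coro}

To see the difficulty, write $Q(x+n_i)=m+2B(x,n_i)+Q(n_i)$ with $m=Q(x)$. If all
$n_i$ are multiples of one vector $v$, these numbers depend only on the pair
$(m,2B(x,v))$. This pair fills out a box of size $N^2\times N$ fairly evenly, and
Fact~\ref{fact:vN} can be used. If the differences of the $n_i$ span $\RR^d$,
the numbers determine $(m,x)$. This point lies on the paraboloid $m=Q(x)$, which
has density of order $N^{-2}$ in its box. There is then no free variable left,
and averaged forms of Chowla's conjecture do not apply.

\section{General setting}\label{sec:general}

\begin{definition}
A configuration $F\colon\ZZ^d\to[-1,1]$ is \emph{centred along lines} if
\[
   \sum_{x\in N\Omega}F(x)\prod_{i=1}^lF(x+j_iv)\,=\,o(N^d)
\]
for every region $\Omega\subset\{Q>0\}$, every non-zero $v\in\ZZ^d$, every
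$l\ge0$ and all non-zero integers $j_1,\dots,j_l$, which need not be distinct.
\end{definition}

\begin{theorem}\label{thm:upgrade}
Assume \eqref{eq:signature}. Let $F_0,\dots,F_k\colon\ZZ^d\to[-1,1]$ be
$\vG$-invariant, and let $F_0$ be centred along lines. For all non-zero
$n_1,\dots,n_k\in\ZZ^d$ and every region $\Omega\subset\{Q>0\}$,
\[
   \sum_{x\in N\Omega}F_0(x)\prod_{i=1}^kF_i(x+n_i)\,=\,o(N^d).
\]
\end{theorem}

The proof ends in Section~\ref{sec:complexity}. After merging factors with the
same shift, we may assume that $k\ge1$ and that $n_0=0,n_1,\dots,n_k$ are
distinct. Suppose that the sum, divided by $N^d$, has a non-zero limit along some
sequence of $N$. We first turn this into a statement about a probability
measure that is invariant under $W\rtimes H$.

Let $F=(F_0,\dots,F_k)$. Along a subsequence, the measures
$N^{-d}\sum_{x\in\ZZ^d}\delta_{(x/N,\,T_xF)}$ converge vaguely. The limit has
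Lebesgue measure as its first marginal, so it can be written as
$\int\delta_\omega\otimes\nu_\omega\dd\omega$ with probability measures
$\nu_\omega$ on $([-1,1]^{k+1})^{\ZZ^d}$. We have $T_{\gamma x}F=\gamma T_xF$. For
almost every $\omega$ with $Q(\omega)>0$, the measure $\nu_\omega$ is therefore
shift invariant and satisfies $\nu_{\gamma\omega}=\gamma\nu_\omega$ for
$\gamma\in\vG$. It also satisfies
$\int\phi_0(0)\prod_i\phi_0(j_iv)\dd\nu_\omega(\phi)=0$ for all $v$ and $j_i$ as
in the definition. By assumption,
\[
   c(\omega)=\int\prod_{i=0}^k\phi_i(n_i)\dd\nu_\omega(\phi)
\]
is non-zero on a subset of $\{Q>0\}$ of positive measure.

By Fubini's theorem, there is $\omega_0$ with $Q(\omega_0)>0$ such that the above
properties hold at $\omega=g^{-1}\omega_0$ for almost all $g\in G$, while
$c(g^{-1}\omega_0)\ne0$ for a set of $g$ of positive measure. The space
$\omega_0^\perp$ has signature $(p-1,q)$. By \eqref{eq:signature}, it contains a
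subspace $W$ as in Section~\ref{sec:prelim}, which we now fix. The group $H$
fixes $\omega_0$.

A \emph{marked lattice} $\xi=(\Delta,u)$ consists of a translate $\Delta$ of a
lattice $L\in\cL$ and a map $u=(u_0,\dots,u_k)\colon\Delta\to[-1,1]^{k+1}$.
Choose $L=g\ZZ^d$ according to Haar measure, then $t\in\RR^d/L$ uniformly, and
then $\phi$ with law $\nu_{g^{-1}\omega_0}$. Put $\Delta=t+L$ and
$u(t+gn)=\phi(n)$. By the invariance properties of $\nu_\omega$, the law of $\xi$
does not depend on the representatives $g$ and $t$, and it is invariant under
$\RR^d\rtimes H$. We call it the \emph{initial law}. Writing $f=u_0$, we have
\begin{equation}\label{eq:lines}
   \EE\Bigl[f(y)\prod_{i=1}^lf(y+j_iv)\Bigm|\Delta\Bigr]=0
   \qquad(y\in\Delta,\ 0\ne v\in L,\ j_i\ne0).
\end{equation}

Choose a continuous section $L\mapsto g(L)$ of $G\to\cL$ over an open set, and a
continuous function $\chi\colon\cL\to[0,1]$ with compact support in that set,
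such that $\int\chi(L)\,c(g(L)^{-1}\omega_0)\dd L\ne0$. After changing the sign
of $F_1$ if necessary, this integral is positive. Put $v(L)=g(L)v$ for
$v\in\ZZ^d$. Fix a non-zero continuous function $\psi\colon W^\perp\to[0,1]$ with
compact support. For $y\in\Delta$, the tuple $(y+n_0(L),\dots,y+n_k(L))$ is a
\emph{copy} of the pattern, with \emph{weight} $\chi(L)\psi(y^\perp)$. Choose
$\tau$ so large that all vertices of all copies of positive weight lie in the
slab
\[
  \Sigma=\{y\in\Delta:|y^\perp|<\tau\},\qquad\text{and put}\qquad
  \Sigma_R=\{y\in\Sigma:|\pi y|\le R\}.
\]
For $R\ge1$, at most $C_\Delta R^3$ points of $\Sigma$ project into any given
ball of radius $R$.

Let $\cM$ be the set of all $W\rtimes H$-invariant laws of marked lattices under
which $(\Delta,f)$ is distributed as under the initial law. A \emph{site
function} is a bounded Borel function $w(\xi,y)$, with $y\in\Sigma$, that is
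unchanged when $\xi$ and $y$ are translated by the same element of $W$. We often
write $w(y)$, and we set $w=0$ on $\Delta\setminus\Sigma$. Every law in $\cM$ has
a finite Palm measure $\mm$ on the space of pairs $(\xi,y)$ modulo $W$. It is
given by
\[
   \mm(w)=\EE\sum_{y\in\Sigma}\vartheta(\pi y)\,w(\xi,y)
\]
for any probability density $\vartheta$ on $W$, and it is $H$-invariant. We use
Campbell's formula and the mass transport principle freely; see \cite{LP}. By
the ergodic theorem for $W$, the limit
\[
   \dens(w)=\lim_{r\to\infty}\frac{1}{\operatorname{vol}(rE)}
   \sum_{y\in\Sigma,\ \pi y\in rE}w(y)
\]
exists almost surely and is the same for each ball or cube $E\subset W$. Its
expectation is $\mm(w)$.

Let $\Phi_i(\xi,y)$ be the weight of the copy whose $i$th vertex is $y$,
multiplied by the marks $u_j$ at its $j$th vertex for all $j\ne i$. By mass
transport, the number
\begin{equation}\label{eq:Lambda}
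   \Lambda=\mm(u_i\Phi_i)
\end{equation}
does not depend on $i$. Our choice of $\chi$ gives $\Lambda>0$ for the initial
law.

\section{Averaging over the stabiliser}\label{sec:kernels}

Pulling back copies in $h\Delta$ by $h\in H$ produces many stretched copies of
the pattern in $\Delta$. We now show that the edges of these copies form a graph
with boundedly many large eigenvalues. Fix a non-zero $v\in\ZZ^d$ and, for
$L\in\cL$ and $z\in L$, put
\begin{equation}\label{eq:kernel}
   \varrho_r(z)=\int\chi(hL)\,\mathbf{1}\bigl[hz=v(hL)\bigr]\dd\beta_r(h).
\end{equation}
This kernel is non-negative and has total mass at most $1$. For $r\ge1$, it is
supported where $|\pi z|\le b_0r$, with $b_0$ independent of $L$ and $r$. The dual
group of $L$ is $\RR^d/L^{\#}$, where $L^\#$ is the dual lattice with respect to
$B$.

\begin{prop}\label{prop:kernel}
For almost every $L$ and every $\eta>0$, there is a constant $C$ such that, for
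all large $r$, one has $\varrho_r=\varrho'+\varrho''$ with
$\|\varrho'\|_\infty\le Cr^{-3}$ and $\|\widehat{\varrho''}\|_\infty\le\eta$. In
particular, $\|\varrho_r\|_\infty\to0$.
\end{prop}

\begin{proof}
Apply Fact~\ref{fact:BN} to $\cL$, with short arcs and small $\eps$, and use the
uniform continuity of compactly supported functions. It follows that, for almost
every $L$, the law of $a_s\kappa L$ with $\kappa$ uniform in $K$ tends to Haar
measure as $s\to\infty$. Fix such an $L$.

The space $\cT$ of pairs $(L',\theta)$ with $\theta\in\RR^d/L'^{\#}$ is the
quotient of $\RR^d\rtimes G$ by a lattice. The function
$\varphi(L',\theta)=\chi(L')\exp(2\pi\mathrm{i}B(\theta,v(L')))$ is continuous,
has compact support and has integral zero. Moreover,
$\widehat{\varrho_r}(\theta)=\int\varphi(hL,h\theta)\dd\beta_r(h)$. Let
$\varphi_K$ be the $K$-average of $\varphi$, and put
\[
   E(n,s)=\tfrac{1}{n!}L^{\#}+\{z:|z^\perp|\le n,\ |\pi z|\le n/s\}.
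\]
We claim that there is an $n$ such that
$\bigl|\int_K\varphi_K(a_s\kappa(L,\theta))\dd\kappa\bigr|\le\eta$ whenever
$s\ge n$ and $\theta\notin E(n,s)$. Given this, $|\widehat{\varrho_r}|\le\eta$
outside $E(n,r)$ for $r\ge n$. The image of $E(n,r)$ in the dual group has measure
$O(r^{-3})$. So we may define $\widehat{\varrho'}$ as the restriction of
$\widehat{\varrho_r}$ to this set.

Suppose that the claim fails, as witnessed by $s_n\ge n$ and
$\theta_n\notin E(n,s_n)$. Let $\sigma_n$ be the law of
$a_{s_n}\kappa(L,\theta_n)$. Along a subsequence, $\sigma_n$ converges to a
probability measure $\sigma$ that projects to Haar measure on $\cL$. The measure
$\sigma_n$ is invariant under $a_{s_n}Ka_{s_n}^{-1}$, and every element of $U$ is
a limit of elements of these groups. Hence $\sigma$ is $U$-invariant. We obtain a
contradiction by showing that $\sigma$ is Haar measure on $\cT$.

Since $U$ is ergodic on $\cL$, almost every $U$-ergodic component of $\sigma$
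projects to Haar measure. By Ratner's theorem \cite{Ratner}, such a component is
the invariant probability measure on a closed orbit of a connected group
$S\supseteq U$, and $S$ must project onto $G$. By irreducibility, the Lie algebra
of $S$ either contains $\RR^d$ or meets it trivially. In the first case, the
component is Haar measure. In the second case, Whitehead's lemma shows that $S$ is
the stabiliser of a point $z\in\RR^d$. As $U\subset S$, this point lies in the
fixed space $V_0=W^\perp\oplus\RR e_+$ of $U$. For $(L',\theta)$ on the orbit,
$\theta-z$ is fixed modulo $L'^\#$ by a lattice in $G$. By Borel's density
theorem, this lattice fixes no non-zero vector, so its fixed points on the torus
form a finite group. Thus $\theta-z$ is a torsion point. It therefore suffices to
show that $\sigma(Z)=0$ for
\[
   Z=\bigl\{(L',\theta):\ \theta+\tfrac1mL'^{\#}\text{ contains some }z\in V_0
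   \text{ with }|z^\perp|<C,\ |z_+|<C\bigr\},
\]
for each fixed $m\in\NN$ and $C>0$. We use the linearisation method of Dani and
Margulis \cite{DM}.

For $\delta>0$, put $[z]=\max\{|z_+|/C,\,|z_0|/\delta,\,|z_-|/\delta\}$, and fix
$M>1$. Let $O\supseteq Z$ be the open set of pairs for which
$\theta+\frac1mL'^\#$ contains a point $z$ with $|z^\perp|<C$ and $[z]<1$. Let $O'$
be the open set of pairs for which $\frac1mL'^\#$ contains no non-zero $z$ with
$|z^\perp|\le2C$ and $[z]\le2M$. By irreducibility, almost every $L'^\#$ meets
$V_0$ only in $0$. Hence $\sigma(O')\to1$ as $\delta\to0$.

Let $n$ be large, write $s=s_n$, and let
$Y=\{\kappa:a_s\kappa(L,\theta_n)\in O\cap O'\}$. For $\kappa\in Y$, pick
$z\in\theta_n+\frac1mL^\#$ with $|z^\perp|<C$ and $[a_s\kappa z]<1$. As
$\theta_n\notin E(n,s)$, we have $|\pi z|>n/s$, so
$\max_{\kappa'}[a_s\kappa'z]>M$. Thus the component $I$ of
$\{\kappa':[a_s\kappa'z]<M\}$ that contains $\kappa$ is an open arc on which the
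supremum of $[a_s\kappa'z]$ equals $M$. For $\kappa'\in I\cap Y$, the definition
of $O'$ forces the point picked for $\kappa'$ to be $z$ again. Consequently,
$[a_s\kappa'z]<1$ on $I\cap Y$. By Fact~\ref{fact:trig}, the set $Y$ occupies a
proportion $O(M^{-1/2})$ of $I$. Every compact subset of $Y$ has a cover by such
arcs of multiplicity at most $2$. This gives $\sigma_n(O\cap O')=O(M^{-1/2})$, and
so
\[
   \sigma(Z)\le1-\sigma(O')+O(M^{-1/2}),
\]
with an absolute implied constant. Let $\delta\to0$ and then $M\to\infty$.
\end{proof}

The next lemma transfers this to matrices with arbitrary signs. Part (1) is a
version of the local-to-global inequality for graphs of low threshold rank from
\cite{BRS}; see also \cite{AHRS}.

\begin{lemma}\label{lem:matrix}
Let $L$ be as in Proposition~$\ref{prop:kernel}$, and let $\eps,C_0>0$. There are
$n\in\NN$ and $\sigma>0$ such that the following holds for all large $r$. Let $Z$
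be a subset of a translate of $L$ with $\card Z\le C_0r^3$, and let $A$ be a real
$Z\times Z$ matrix with $|A(y,z)|\le\varrho_r(z-y)$.
\begin{enumerate}
\item The matrix $A$ has at most $n$ singular values of size $\eps$ or more.
\item If\/ $\sum_{y,z}|A(y,z)|\le\sigma r^3$, the operator norm of $A$ is at most
$\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:kernel} and Plancherel's theorem, any two maps $X,Y$ from
$Z$ to a Euclidean space satisfy
\begin{equation}\label{eq:expand}
  \sum_{y,z}\varrho_r(z-y)\langle X(y),Y(z)\rangle\le
  \eta\|X\|_2\|Y\|_2+Cr^{-3}\sum_{y,z}|\langle X(y),Y(z)\rangle| ,
\end{equation}
where $C=C(\eta)$.

(1) Suppose that $n$ singular values are at least $\eps$. Use the corresponding
left and right singular vectors as the coordinates of maps
$X,Y\colon Z\to\RR^n$. Then $\|X\|_2^2=\|Y\|_2^2=n$ and
$\sum_{y,z}\langle X(y),Y(z)\rangle^2=n$. Omitting terms with a zero vector, we get
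\[
  \eps^2n^2\le\Bigl(\sum_{y,z}\varrho_r(z-y)|\langle X(y),Y(z)\rangle|\Bigr)^2
  \le n\sum_{y,z}\varrho_r(z-y)\frac{\langle X(y),Y(z)\rangle^2}{|X(y)||Y(z)|}
\]
from the Cauchy--Schwarz inequality. Apply \eqref{eq:expand} to $X\otimes X/|X|$
and $Y\otimes Y/|Y|$. The last sum is then at most
\[
   \eta n+Cr^{-3}\sum_{y,z}|\langle X(y),Y(z)\rangle|\le\eta n+CC_0\sqrt n .
\]
With $\eta=\eps^2/2$, this bounds $n$.

(2) Let $X,Y\colon Z\to[0,\infty)$ have norm $1$, and split both at the level
$Mr^{-3/2}$. The large parts have $\ell^1$-norm at most $r^{3/2}/M$, while
$\|X\|_1,\|Y\|_1\le\sqrt{C_0r^3}$. Using \eqref{eq:expand} for the terms that
involve a large part, we obtain
\[
   \sum_{y,z}|A(y,z)|X(y)Y(z)\le2\eta+2C\sqrt{C_0}/M+M^2\sigma .
\]
Choose first $\eta$, then $M$, and then $\sigma$.
\end{proof}

We write $\varrho_r^{ij}$ for the kernel \eqref{eq:kernel} with $v=n_j-n_i$, and
take $b_0$ large enough for all $i\ne j$. For an array
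$\phi=(\phi_0,\dots,\phi_k)$ on $\Sigma$ and $y\in\Sigma$, define
\begin{equation}\label{eq:P}
   P_{i,r}\phi(y)=\int\Phi_i\bigl(h(\Delta,\phi),hy\bigr)\dd\beta_r(h)
   =\sum_{(z_j)_{j\ne i}}p_{i,r}\bigl(y;(z_j)\bigr)\prod_{j\ne i}\phi_j(z_j),
\end{equation}
where the $z_j$ run over $\Sigma$. The weights $p_{i,r}$ depend on $\Delta$, but
not on $\phi$. They are non-negative, their sum is at most $1$, and their marginal
in $z_j$ is at most $\varrho^{ij}_r(z_j-y)$. Put
$P_r\phi=(P_{0,r}\phi,\dots,P_{k,r}\phi)$. The following lemma uses the sampling
idea of Katz and Trevisan \cite{KT}.

\begin{lemma}\label{lem:net}
For almost every $\Delta$ and every $\eps>0$, there is a set of\/ $\exp(o(r^3))$
arrays on $\Sigma_r$, with entries in $[-1,1]$, such that $P_r\phi$ lies within
$\ell^2(\Sigma_r)$-distance $\eps r^{3/2}$ of one of them whenever $\phi$ has
entries in $[-1,1]$.
\end{lemma}

\begin{proof}
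Fix a small $\delta>0$. Independently for all $j$ and all
$z\in\Sigma_{(1+b_0)r}$, let $\phi'_j(z)$ equal
$\delta^{-1}\operatorname{sgn}\phi_j(z)$ with probability $\delta|\phi_j(z)|$, and
$0$ otherwise. For $y\in\Sigma_r$, the mean of $P_{i,r}\phi'(y)$ is
$P_{i,r}\phi(y)$. Two terms in \eqref{eq:P} are independent unless they share some
$z_j$. So the variance is at most
$\delta^{-2k}\sum_j\|\varrho_r^{ij}\|_\infty=o(1)$. For large $r$, Markov's
inequality gives an outcome $\phi'$ for which $P_r\phi'$ is within $\eps r^{3/2}$ of
$P_r\phi$, and for which at most a proportion $3\delta$ of the entries are non-zero.
There are at most $\exp(C\delta\log(1/\delta)r^3)$ such arrays $\phi'$. Truncate the
entries of $P_r\phi'$ to $[-1,1]$, and note that $\delta$ was arbitrary.
\end{proof}

\section{An extremal marking}\label{sec:extremal}

We now keep $f$ and replace the other marks by optimal ones. Given a law in $\cM$,
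let $\cI$ be the $\sigma$-algebra of $H$-invariant sets in its Palm space, and put
\[
   D_i=\EE_\mm[\Phi_i\mid\cI],\qquad D=(D_0,\dots,D_k).
\]
We always choose strictly $H$-invariant versions, with values in $[-1,1]$, of such
conditional expectations. The marks are $H$-invariant site functions, so
\eqref{eq:Lambda} gives $\Lambda=\mm(u_iD_i)$ for every $i$.

\begin{lemma}\label{lem:extremal}
There are $\alpha>0$ and a law in $\cM$ such that $\mm(fD_0)>0$ and
$u_i=\Psi(D_i)$ holds $\mm$-almost everywhere for $1\le i\le k$, where
$\Psi(t)=\max\{-1,\min\{1,t/\alpha\}\}$.
\end{lemma}

\begin{proof}
Choose $\alpha$ so small that
$\mathcal{J}=\Lambda-\frac\alpha2\sum_{i=1}^k\mm(u_i^2)$ is positive for the initial
law. Marked lattices form a bundle with compact fibre over the space of the
$\Delta$, and the law of $\Delta$ is fixed. So $\cM$ is weakly compact. Take the
density $\vartheta$ continuous and compactly supported. Then $\Lambda$ is continuous
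on $\cM$, and $\mm(u_i^2)$ is lower semicontinuous because the slab is open. Hence
$\mathcal{J}$ attains its maximum, and a maximiser has $\mm(fD_0)=\Lambda>0$.

For $i\ge1$, replace $u_i$ by $u_i'=\Psi(D_i)$. This rule is equivariant under
$W\rtimes H$, so it produces another law in $\cM$. As $\Phi_i$ does not involve
$u_i$, the change in $\mathcal{J}$ is
\[
  \mm\bigl(u_i'D_i-\tfrac\alpha2u_i'^2\bigr)-\mm\bigl(u_iD_i-\tfrac\alpha2u_i^2\bigr).
\]
Now $\Psi(t)$ is the unique maximiser of $s\mapsto st-\frac\alpha2s^2$ on $[-1,1]$.
So $u_i=u'_i$ almost everywhere.
\end{proof}

From now on, we work with this law. Let $\cF$ be the $\sigma$-algebra on the Palm
space generated by $L$, $y^\perp$ and the values $D(y+z)$ for $z\in L$. It is
preserved by $H$. Put
\[
   \tilde f=\EE_\mm[f\mid\cF],\qquad
   \phi=\bigl(\tilde f,\Psi(D_1),\dots,\Psi(D_k)\bigr).
\]
The field $D$ satisfies a closed equation, in which every input but one is a
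Lipschitz function of $D$.

\begin{lemma}\label{lem:equation}
As $r\to\infty$, one has $P_r\phi\to D$ almost everywhere with respect to $\mm$.
\end{lemma}

\begin{proof}
Let $\tilde\Phi_i$ be defined like $\Phi_i$, with $\phi$ in place of $u$. Then
$\tilde\Phi_0=\Phi_0$. Let $i\ge1$, and let $w$ be an $\cF$-measurable site function.
Moving the root from vertex $i$ to vertex $0$ gives $\mm(w\Phi_i)=\mm(fw')$, where
$w'$ is $\cF$-measurable by Lemma~\ref{lem:extremal}. Hence
$\mm(w\Phi_i)=\mm(\tilde fw')=\mm(w\tilde\Phi_i)$. So
$\EE_\mm[\Phi_i\mid\cF]=\tilde\Phi_i$ for all $i$. Conditioning on $\cF$ commutes
with the action of $H$, and hence with conditioning on $\cI$. As $D_i$ is
$\cF$-measurable, we get $D_i=\EE_\mm[\tilde\Phi_i\mid\cI]$. Since $\phi$ is
$H$-invariant, $P_{i,r}\phi$ is the $\beta_r$-average of $\tilde\Phi_i$. Now apply
Fact~\ref{fact:BN}.
\end{proof}

Let $\cF^\pm$ be generated by $L$, $y^\perp$ and only those values $D(y+z)$ with
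$\pm z_->0$.

\begin{prop}\label{prop:half}
Up to null sets, $D$ is measurable with respect to both $\cF^+$ and $\cF^-$.
\end{prop}

\begin{proof}
Fix a sign and put $w=D-\EE_\mm[D\mid\cF^\pm]$. By irreducibility, $y\mapsto y_-$
is injective on almost every $\Delta$. Condition on $\Delta$, and order $\Sigma_r$
by decreasing values of $\pm y_-$. By Campbell's formula, $w(y)$ has conditional
mean zero given all $D(y')$ with $\pm y'_->\pm y_-$. Thus the $w(y)$ are bounded
martingale differences. For any fixed array $\zeta$ with entries in $[-1,1]$,
Azuma's inequality shows that
\[
   \Bigl|\sum_{y\in\Sigma_r}\langle w(y),\zeta(y)\rangle\Bigr|\le\eps r^3
\]
fails with probability at most $2\exp(-c\,\eps^2r^3)$, where $c=c(\Delta)>0$. With
probability tending to $1$, it therefore holds for all the arrays of
Lemma~\ref{lem:net} at once. By Lemma~\ref{lem:equation},
$r^{-3/2}\|D-P_r\phi\|_{\ell^2(\Sigma_r)}\to0$ in probability. As $\eps$ is
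arbitrary, $\dens\langle w,D\rangle=0$ almost surely. Hence
$\mm(|w|^2)=\mm(\langle w,D\rangle)=0$.
\end{proof}

\section{Polynomial complexity}\label{sec:complexity}

Proposition~\ref{prop:half} allows us to extrapolate $D$ from a ball to a larger
one, at a loss of precision. Lemmas~\ref{lem:matrix} and \ref{lem:equation} allow us
to regain that precision at the cost of boundedly many choices. Alternating the two
steps gives polynomial complexity. The second step resembles the proof in \cite{MP}
that invariant sets of maps with compact derivative have finite dimension.

For a function $w$ on $\Delta$, put
\[
  \|w\|_r=\sup_{t\in W}\Bigl(r^{-3}\sum_{|\pi y-t|\le r}|w(y)|^2\Bigr)^{1/2},
  \qquad \|w\|_{r,M}=\|w\,\mathbf{1}_{\Sigma_{Mr}}\|_r .
\]
The first norm is invariant under translation by $L$. A ball of radius $r$ meets at
most $27$ cubes of the grid of mesh $r$. So every site function almost surely
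satisfies
\begin{equation}\label{eq:local}
   \limsup_{r\to\infty}\|w\|_{r,M}^2\le27\dens(|w|^2)\qquad\text{for all }M .
\end{equation}

Call a site function \emph{local}, with compact support $\cC\subset\RR^d$ and
constant $n$, if it depends only on $L$, $y^\perp$ and the values $D(y+z)$ for $z$
in a set $Z(L)\subseteq L\cap\cC$ of at most $n$ points, and if it is $n$-Lipschitz
in each of these values. By martingale convergence and polynomial approximation,
local functions are dense in $L^2(\cF)$. Likewise, those with
$\cC\subset\{\pm z_->0\}$ are dense in $L^2(\cF^\pm)$.

For each $l\in\NN$, we can thus choose local functions $\Theta_l$ and
$\Theta_l^\pm$, the latter with supports $\cC_l^\pm\subset\{\pm z_->0\}$, such that
$\tilde f-\Theta_l$ and $D-\Theta_l^\pm$ have $L^2(\mm)$-norm at most $2^{-l}$.
Choose an arc $I_l$ around the identity so short that
\begin{equation}\label{eq:sector}
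   t_1\le\pm(\kappa'^{-1}z)_-\le t_2\qquad(\kappa'\in I_l,\ z\in\cC_l^\pm)
\end{equation}
for some $t_2\ge t_1>0$ that depend on $l$. We collect all errors in the site
function
\[
  \cE_l=|\tilde f-\Theta_l|+\sup_{r\ge r_l}\Bigl(|D-P_r\phi|
  +\sum_\pm\int|D-\Theta_l^\pm|\circ h\,\dd\beta_r^{I_l}(h)\Bigr).
\]
By Fact~\ref{fact:BN} and Lemma~\ref{lem:equation}, we can choose $r_l$ so large
that $\|\cE_l\|_{L^2(\mm)}\le4\cdot2^{-l}$. Then $\dens(\cE_l^2)\to0$ almost surely.

Now fix a typical $\Delta$. By \eqref{eq:local} and Egorov's theorem, there are sets
$\cS$ of markings of $\Delta$, of conditional probability arbitrarily close to $1$,
such that
\begin{equation}\label{eq:egorov}
   \lim_{l\to\infty}\ \sup_{M\in\NN}\ \limsup_{r\to\infty}\ \sup_{\xi\in\cS}\
   \|\cE_l(\xi,\cdot)\|_{r,M}=0 .
\end{equation}
Fix such a set, and equip it with the pseudometrics
$d_{r,M}(\xi,\xi')=\|D(\xi,\cdot)-D(\xi',\cdot)\|_{r,M}$. All constants below may
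depend on $\Delta$ and $\cS$. It is important that $\delta,c$ in the first lemma and
$\eps_0,b$ in the second do not depend on $M$.

\begin{lemma}\label{lem:extrapolate}
For every $\eps>0$, there are $\delta,c\in(0,1)$ such that, for every $M\ge1$, all
large $r$ and all $\xi,\xi'\in\cS$,
\[
   d_{r,M}(\xi,\xi')\le\delta\quad\Longrightarrow\quad d_{r,(1+c)M}(\xi,\xi')\le\eps .
\]
\end{lemma}

\begin{proof}
Choose $l$ such that the supremum over $M$ in \eqref{eq:egorov} is less than
$\eps/8$. Let $n$ be a constant for both $\Theta_l^\pm$, with associated sets
$Z^\pm(L)$. By Fact~\ref{fact:trig}, there is an absolute $c_0\in(0,1)$ such that,
for every unit vector $x\in W$, at least half of all $\kappa\in K$ satisfy
$|\langle\kappa^{-1}e_-,x\rangle|\ge c_0$. Here, the inner product is the Euclidean
one. Put $R=Mr$, $\theta=c_0/(2t_2)$ and $c=c_0t_1\theta/4$.

Let $y\in\Sigma_{(1+c)R}\setminus\Sigma_R$, and let $h=\kappa'a_s\kappa$ have law
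$\beta^{I_l}_{\theta R}$. With probability at least $\frac12$, there is a sign for
which the unit vector $x=\pm\kappa^{-1}e_-$ satisfies
$\langle x,\pi y\rangle\le-c_0|\pi y|$. Consider such an $h$ and this sign. For
$z\in\cC_l^\pm$, condition \eqref{eq:sector} gives $\pi(h^{-1}z)=tx+O(1)$ with
$t_1\theta R\le t\le c_0R$. Then
\[
   |\pi y+tx|^2\le|\pi y|^2-c_0t|\pi y|,\qquad\text{so}\qquad
   |\pi y+tx|\le|\pi y|-\tfrac12c_0t\le(1-c)R .
\]
For large $r$, the point $y+h^{-1}z$ therefore lies in $\Sigma_R$ or outside the
slab.

Write $D$ and $D'$ for the fields of $\xi$ and $\xi'$, and put
$w=|D-D'|\mathbf{1}_{\Sigma_R}$. Since $D$ is $H$-invariant, we get
\[
   |D-D'|(y)\le|D-\Theta_l^\pm|(h\xi,hy)+|D-\Theta_l^\pm|(h\xi',hy)
   +n\sum_{z\in Z^\pm(hL)}w(y+h^{-1}z).
\]
Average over the admissible $h$, and then enlarge the right-hand side by allowing
all $h$ and both signs. This yields
\[
   |D-D'|(y)\le2\cE_l(\xi,y)+2\cE_l(\xi',y)
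   +2n\sum_\pm\int\sum_{z\in Z^\pm(hL)}w(y+h^{-1}z)\dd\beta^{I_l}_{\theta R}(h).
\]
The vectors $h^{-1}z$ lie in $L$ and do not depend on $y$. By the triangle inequality
for $\|\cdot\|_r$, we conclude that $d_{r,(1+c)M}\le\eps/2+(1+4n^2)\,d_{r,M}$ for
large $r$.
\end{proof}

\begin{lemma}\label{lem:contract}
There are $\eps_0,b>0$ with the following property. For every $\delta\in(0,\eps_0]$
and $M\ge1$, there is an $m$ such that, for all large $r$, every subset of $\cS$ of
$d_{r,M+b}$-diameter at most $\delta$ is a union of $m$ sets of $d_{r,M}$-diameter
at most $\delta/2$.
\end{lemma}

\begin{proof}
Put $b=b_0+1$. Fix a reference point $\xi^0$ in the given subset, and let $\xi$ be
any point of it. Denote their fields by $D^0,\phi^0$ and $D,\phi$. For $j\ge1$, we
have
\begin{equation}\label{eq:lip}
   \|\phi_j-\phi_j^0\|_{r,M+b_0}\le\delta/\alpha .
\end{equation}
If $\Theta_l$ has constant $n$, then for large $r$ we also have
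\[
  \|\phi_0-\phi_0^0\|_{r,M+b_0}\le\|\cE_l(\xi,\cdot)\|_{r,M+b_0}
  +\|\cE_l(\xi^0,\cdot)\|_{r,M+b_0}+n^2\delta .
\]
Let $\sigma'>0$, to be specified below. By choosing first $l$ and then $\eps_0$,
independently of $M$, we achieve
\begin{equation}\label{eq:small}
   \|\phi_j-\phi_j^0\|_{r,M+b_0}\le\sigma'\qquad(0\le j\le k)
\end{equation}
for all large $r$.

Change the inputs in \eqref{eq:P} from $\phi^0$ to $\phi$ one at a time, in
increasing order. This gives
\[
   P_{i,r}\phi-P_{i,r}\phi^0=\sum_{j\ne i}A_{ij}(\phi_j-\phi^0_j),
\]
where $A_{ij}$ is the matrix obtained from \eqref{eq:P} by inserting $\phi_{j'}$ for
$j'<j$ and $\phi^0_{j'}$ for $j'>j$. Let $A^0_{ij}$ be the same matrix with $\phi^0$
inserted everywhere. The entries of both are dominated by $\varrho^{ij}_r$. Observe
that $A_{i0}=A^0_{i0}$.

For $t\in W$, restrict $A_{ij}-A^0_{ij}$ to the rows $y\in\Sigma_{Mr}$ with
$|\pi y-t|\le r$. All rows and columns involved then lie in
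\[
   Z_t=\{z\in\Sigma_{(M+b_0)r}:|\pi z-t|\le(1+b_0)r\}.
\]
There are $C_0$ and $C_1$, independent of $t$ and $M$, with $\card Z_t\le C_0r^3$ and
$\|w\|_{\ell^2(Z_t)}\le C_1r^{3/2}\|w\|_{r,M+b_0}$. By \eqref{eq:small}, the absolute
values of the entries of the restricted matrix have sum at most
\[
   \sum_{j'}\|\phi_{j'}-\phi^0_{j'}\|_{\ell^1(Z_t)}\le(k+1)\sqrt{C_0}\,C_1\sigma'r^3 .
\]
Apply Lemma~\ref{lem:matrix}(2) to half of this matrix. We can thus choose $\sigma'$,
independently of $M$ and $\delta$, to make its operator norm as small as we wish. In
view of \eqref{eq:lip}, we may arrange that
\[
   \sum_i\ \sum_{j\ge1,\ j\ne i}
   \bigl\|(A_{ij}-A^0_{ij})(\phi_j-\phi_j^0)\bigr\|_{r,M}\le\delta/20 .
\]
By \eqref{eq:egorov}, $\|D-P_r\phi\|_{r,M}\to0$ uniformly on $\cS$. For large $r$, it
follows that $D-D^0$ is within $\|\cdot\|_{r,M}$-distance $\delta/10$ of the array
\begin{equation}\label{eq:linear}
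   \Bigl(\sum_{j\ne i}A^0_{ij}(\phi_j-\phi_j^0)\Bigr)_{0\le i\le k}.
\end{equation}

The matrices $A^0_{ij}$ do not depend on $\xi$, and they have norm at most $1$. The
vectors $\phi_j-\phi^0_j$ have norm $O_M(r^{3/2})$ in $\ell^2(\Sigma_{(M+b_0)r})$. By
Lemma~\ref{lem:matrix}(1) with $Z=\Sigma_{(M+b_0)r}$, each $A^0_{ij}$ is arbitrarily
close in norm to a matrix whose rank is bounded independently of $r$ and $\xi^0$.
Hence the arrays \eqref{eq:linear} can be covered by a bounded number $m$ of sets of
$\ell^2(\Sigma_{Mr})$-diameter at most $\delta r^{3/2}/4$. The corresponding sets of
markings have $d_{r,M}$-diameter at most $\delta/4+2\delta/10<\delta/2$.
\end{proof}

\begin{prop}\label{prop:poly}
For every $\eps>0$, there are $M,C\ge1$ and an unbounded set of radii $r$ for which
$\cS$ is a union of at most $r^C$ sets of $d_{r,M}$-diameter at most $\eps$.
\end{prop}

\begin{proof}
We may assume $\eps\le\eps_0$. There is an absolute constant $C_2$ with
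$\|w\|_{r'}\le C_2\|w\|_r$ for $r\le r'\le2r$. Take $\delta$ and $c$ from
Lemma~\ref{lem:extrapolate} for $\eps/C_2$. Choose $n$ with $2^{-n}\eps\le\delta$, and
then $M$ so large that $M-nb\ge1$ and $(1+c)(M-nb)\ge(1+c/2)M$.

Let $r$ be large, and consider a set of $d_{r,M}$-diameter at most $\eps$. After $n$
applications of Lemma~\ref{lem:contract}, it is a union of $m'$ sets of
$d_{r,M-nb}$-diameter at most $\delta$, where $m'$ does not depend on $r$. By
Lemma~\ref{lem:extrapolate}, each of these has $d_{r,(1+c/2)M}$-diameter at most
$\eps/C_2$. Its $d_{(1+c/2)r,M}$-diameter is therefore at most $\eps$. For one large
radius $r_0$, finitely many sets of $d_{r_0,M}$-diameter at most $\eps$ cover $\cS$,
because $\Sigma_{Mr_0}$ is finite. By induction, $O(m'^{\,j})$ sets suffice at the
radius $(1+c/2)^jr_0$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:upgrade}$]
Let $\Delta$ and $\cS$ be as above, and let $\eps>0$. Take $r$ and $M$ from
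Proposition~\ref{prop:poly}, and put $R=Mr$. Since $O(M^3)$ balls of radius $r$ cover
a ball of radius $R$, there are at most $R^C$ functions $\zeta\colon\Sigma_R\to[-1,1]$
such that every $\xi\in\cS$ satisfies
\begin{equation}\label{eq:approx}
   \sum_{y\in\Sigma_R}|D_0(y)-\zeta(y)|\le C'\eps R^3
\end{equation}
for one of them. Here, $C'$ depends only on $\Delta$.

By Minkowski's theorem, there are an integer $J\asymp R^{3/d}$ and a non-zero $v\in L$
with $|v^\perp|\le1/J$ and $|\pi v|\le R/J$. Extend $\zeta$ by zero. Then
\[
   \sum_{y\in\Sigma_R}f(y)\zeta(y)=\sum_{y}\frac1J\sum_{j=0}^{J-1}f(y+jv)\zeta(y+jv),
\]
where $y$ runs over the $O(R^3)$ points of $\Delta$ with $|y^\perp|\le\tau+1$ and
$|\pi y|\le2R$. Expand the $2s$th moment of an inner sum, conditional on $\Delta$. By
\eqref{eq:lines}, every term in which some index $j$ occurs exactly once vanishes.
Only $O_s(J^s)$ terms remain. Hence $\sum_yf(y)\zeta(y)$ has conditional
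$L^{2s}$-norm $O_s(R^3J^{-1/2})$. Choose $s$ with $3s/d>C$. By Markov's inequality,
with conditional probability tending to $1$, we have
$|\sum_yf(y)\zeta(y)|\le\eps R^3$ for all our functions $\zeta$ at once.

Together with \eqref{eq:approx}, this gives $|\dens(fD_0)|\le(C'+1)\eps$ almost surely
on $\cS$. As $\eps$ is arbitrary and $\cS$ has conditional probability arbitrarily
close to $1$, we get $\dens(fD_0)=0$ almost surely. Taking expectations yields
$\mm(fD_0)=0$, which contradicts Lemma~\ref{lem:extremal}.
\end{proof}

\section{Liouville and M\"obius shifts of quadratic forms}\label{sec:NT}

It remains to verify the hypothesis on lines. We start with an elementary count.

\begin{lemma}\label{lem:count}
Let $\Omega$ be a region and let $v\in\ZZ^d$ be non-zero. There is a constant $C$ such
that every function $w\colon\ZZ^2\to[0,\infty)$ satisfies
\[
   \frac{1}{N^d}\sum_{x\in N\Omega}w\bigl(Q(x),2B(x,v)\bigr)\le
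   C\Bigl(\frac{1}{N^3}\sum_{|m|\le CN^2}\ \sum_{|b|\le CN}w(m,b)^2\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, it suffices to show that $O(N^{2d-3})$ pairs
$x,x'\in N\Omega$ satisfy $Q(x)=Q(x')$ and $B(x-x',v)=0$. With $y=x-x'$ and $z=x+x'$,
these conditions read $B(y,v)=B(y,z)=0$. The case $y=0$ contributes $O(N^d)$. Otherwise,
write $y=ty'$ with $t\in\NN$ and $y'$ primitive. The integer vectors $z$ with
$B(y',z)=0$ form a lattice of rank $d-1$. It has covolume $\gg|y'|$ and contains $d-1$
independent vectors of length $O(N)$. So there are $O(N^{d-1}/|y'|)$ choices for $z$.
Since $y'$ lies in a fixed lattice of rank $d-1$ and $|y'|\ll N/t$, the total is
\[
   \ll N^{d-1}\sum_{t\ge1}(N/t)^{d-2}\ll N^{2d-3},
\]
where we have used $d\ge4$.
\end{proof}

\begin{prop}\label{prop:lines}
If $f\colon\ZZ\to[-1,1]$ is locally uniform, then $f\circ Q$ is centred along lines.
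\end{prop}

\begin{proof}
Fix $\Omega$, of positive volume, and $v$. For $m,b\in\ZZ$, consider the sequence
$z_j=f(m+jb+j^2Q(v))$ in $[-1,1]^\ZZ$. When $(m,b)=(Q(x),2B(x,v))$, we have
$z_j=f(Q(x+jv))$. Let $\rho'_N$ be the law of $z$ for $x$ uniform in $N\Omega$. Let
$\rho_N$ be its law for $(m,b)$ uniform in the box of Lemma~\ref{lem:count}. Pass to any
subsequence along which both converge, with limits $\rho'$ and $\rho$.

Both limits are shift invariant. For $\rho$, this holds because the shift corresponds to
$(m,b)\mapsto(m+b+Q(v),\,b+2Q(v))$, which almost preserves the box. By
Fact~\ref{fact:vN}, $z_0$ is $\rho$-orthogonal to all polynomials in the other
coordinates. So its conditional expectation given these coordinates is zero. By
Lemma~\ref{lem:count}, $\rho'$ is absolutely continuous with respect to $\rho$. The
density is shift invariant, and hence agrees almost everywhere with a function of
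$(z_j)_{j\ge1}$. Consequently, $z_0$ is also $\rho'$-orthogonal to all polynomials in
the other coordinates, which is the claim.
\end{proof}

We can now prove the main result, in a form that allows arbitrary lower-order terms.

\begin{theorem}\label{thm:main}
Let $Q$ be a non-degenerate integral quadratic form of signature $(p,q)$ in $d\ge4$
variables, with $p\ge2$ and $q\ge1$. Let $\ell_0,\dots,\ell_k$ be polynomials of degree
at most $1$ with integer coefficients, such that $\ell_i-\ell_0$ is non-constant for
$1\le i\le k$. Let $f_0$ be $\lambda$, $\mu$ or any other locally uniform function, and
let $f_1,\dots,f_k\colon\ZZ\to\CC$ be bounded. Then
\[
   \sum_{x\in N\Omega}\ \prod_{i=0}^kf_i\bigl(Q(x)+\ell_i(x)\bigr)\,=\,o(N^d)
\]
for every region $\Omega\subset\{Q>0\}$. If $q\ge2$, this holds for every region in
$\RR^d$.
\end{theorem}

\begin{proof}
By multilinearity, we may assume that all $f_i$ take values in $[-1,1]$. Since $B$ is
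non-degenerate, there are $a\in\NN$, $n_i\in\ZZ^d$ and $c_i\in\ZZ$ with
\[
    a^2\bigl(Q(x)+\ell_i(x)\bigr)=Q(ax+n_i)+c_i ,
\]
and $n_i\ne n_0$ for $i\ge1$. Let $f'_i(m)$ be $f_i((m+c_i)/a^2)$ when $a^2\mid m+c_i$,
and $0$ otherwise. Then $f_0'$ is locally uniform. The configurations $F_i=f'_i\circ Q$
are $\vG$-invariant, and so is the indicator function $F_{k+1}$ of $a\ZZ^d$. Choose a
non-zero $n\equiv-n_0\bmod a$. With $y=ax+n_0$, our sum equals
\[
   \sum_{y\in aN\Omega}F_0(y)\,F_{k+1}(y+n)\prod_{i=1}^kF_i(y+n_i-n_0)+o(N^d).
\]
Now apply Proposition~\ref{prop:lines} and Theorem~\ref{thm:upgrade}. If $q\ge2$, the
same argument for $-Q$, $-\ell_i$ and $f_i(-\,\cdot)$ covers the cone $\{Q<0\}$, while
$\{Q=0\}$ is a null set.
\end{proof}

Taking $\ell_i(x)=2B(x,n_i)+Q(n_i)$ gives \eqref{eq:intro} and
Corollary~\ref{coro:quaternion}. As $\lambda$ is completely multiplicative, the theorem
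also proves Chowla's conjecture on polynomial values for the products
$\prod_i(Q+\ell_i)$, which have arbitrarily large degree in a fixed number of variables.
Let us state the consequences for the shift spaces. We call $F$ \emph{generic} for $\nu$
in $\Omega$ if the law of $T_xF$, with $x$ uniform in $N\Omega$, converges to $\nu$.

\begin{coro}\label{coro:shifts}
Let $Q$ and $\Omega$ be as in Theorem~$\ref{thm:main}$, with $\Omega$ of positive volume.
\begin{enumerate}
\item The configuration $\lambda\circ Q$ is generic in $\Omega$ for the uniform Bernoulli
measure. In particular, $\XX_{\lambda\circ Q}$ is the full shift $\{\pm1\}^{\ZZ^d}$.
\item The configuration $\mu^2\circ Q$ is generic in $\Omega$ for a measure that does not
depend on $\Omega$, its Mirsky measure. The configuration $\mu\circ Q$ is generic for the
measure obtained from it by attaching independent fair signs.
\item Let $S$ be a continuous $\ZZ^d$-action of zero topological entropy on a compact
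metric space $Y$. For $f\in\{\lambda,\mu\}$, every $\varphi\in C(Y)$ and every $y\in Y$,
\[
    \sum_{x\in N\Omega}f\bigl(Q(x)\bigr)\,\varphi(S_xy)\,=\,o(N^d).
\]
\end{enumerate}
\end{coro}

\begin{proof}
By Theorem~\ref{thm:main}, all non-trivial correlations of $\lambda\circ Q$ vanish, which
is (1).

For (2), note that $O(N^2/P+1)$ integers $|m|\le CN^2$ are divisible by the square of a
prime larger than $P$. By Lemma~\ref{lem:count}, the $x$ for which $Q(x)$ has this property
have upper density $O(P^{-1/2})$. So $\mu^2\circ Q$ is approximated in density by periodic
configurations, and all its pattern frequencies exist and are independent of $\Omega$. By
Theorem~\ref{thm:main}, every correlation of $\mu\circ Q$ with an odd exponent vanishes.
These moments determine the limit measure, and they are the moments of the one described.

For (3), we adapt Sarnak's argument from \cite{Sarnak}. Assume that $\varphi$ takes values in
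$[-1,1]$, and let $\eps>0$. Since the entropy is zero, the blocks
$(\varphi(S_{x+n}y))_{n\in\{1,\dots,J\}^d}$ can be approximated uniformly within $\eps$ by
$\exp(o(J^d))$ blocks $\zeta$ with entries in $[-1,1]$. By (1), (2) and Hoeffding's
inequality, the $x$ with
\[
    \Bigl|\sum_{n\in\{1,\dots,J\}^d}f\bigl(Q(x+n)\bigr)\zeta(n)\Bigr|\ge\eps J^d
\]
have relative density at most $2\exp(-\eps^2J^d/2)$, for each $\zeta$. For large $J$, the
union of these sets has relative density less than $\eps$. Averaging over $n$ then bounds the
mean of $f(Q(x))\varphi(S_xy)$ by $3\eps+o(1)$ in absolute value.
\end{proof}

\begin{remark}
Every non-degenerate indefinite form in $d\ge4$ variables satisfies \eqref{eq:signature} up
to sign. So its Liouville shift is always the full shift. The proof does not distinguish
between isotropic and anisotropic forms, and it gives no rate of convergence. \exend
\end{remark}

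The argument needs a copy of $\PSL(2,\RR)$ in the stabiliser of a typical vector. It therefore
says nothing about definite forms, about the interior of the light cone of a Lorentzian form,
or about $d\le3$. In particular, it does not prove Chowla's conjecture for $\ZZ$ or for
quadratic fields. For the real quadratic shifts of \cite{BBHLN}, the normaliser is infinite,
but typical stabilisers are finite. It would be interesting to decide the case of the sum of
four squares, where the integral orthogonal group is finite, and to find an analogue of
Theorem~\ref{thm:upgrade} for the von Mangoldt function.

\end{document}
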